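\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GE}{\mathrm{GE}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
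\newcommand{\CM}{\mathcal C}
\newcommand{\free}{\mathop{\mbox{\Large$*$}}}

\begin{document}

\title{The group $\GL_2$ over polynomial rings and the Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the structure of the group $\GL_2(k[x,y])$ for an arbitrary field $k$. Modulo scalars, it is a free product with one factor for each rank two vector bundle on $\PP^2$ that is trivial on the line at infinity. The factor is the elementary subgroup, a group of Cohn matrices, or a free group of rank $|k|$, according as the bundle has two, one or no independent sections. For the first Weyl algebra we obtain a similar decomposition, whose non-free factors are labelled by pairs of points of the Calogero--Moser spaces. We also find the isomorphism type of $\GL_2(k[x_1,\dots,x_d])$, which turns out to be the same for all $d\ge2$.
\end{abstract}

\maketitle

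\section{Introduction}

A classical theorem of Nagao~\cite{N} describes the invertible $2\times2$ matrices over a polynomial ring in one variable by generators and relations:
\[
\GL_2(k[t])=\GL_2(k)*_{B(k)}B(k[t])\,,
\]
where $B$ stands for the upper triangular matrices. Cohn~\cite{C} discovered that in two or more variables the same amalgam gives only the subgroup $\GE_2$ generated by the elementary and diagonal matrices, and that this subgroup is proper. His example is the case $h=1$, $a=x$, $b=y$ of the matrix
\begin{equation}\label{cohn}
\begin{pmatrix}1-hab&ha^2\\-hb^2&1+hab\end{pmatrix}.
\end{equation}
Since Suslin~\cite{Su} has shown that $\SL_r(k[x_1,\dots,x_d])$ is generated by elementary matrices for $r\ge3$, the case $r=2$ is exceptional, and one is left with the question of what replaces Nagao's theorem. Several partial answers are known. Wright~\cite{Wr} wrote the whole group as an amalgam, one factor of which is not described explicitly. Grunewald, Mennicke and Vaserstein~\cite{GMV} constructed free quotients of $\SL_2(k[x,y])$ for finite $k$. Krsti\'c and McCool~\cite{KM} showed, for every $k$, that a free quotient of infinite rank remains after all unipotent matrices are factored out. More recently, matrices with an entry of degree at most two were classified in~\cite{CKP}, for $k$ algebraically closed of characteristic zero. As far as we know, no presentation of the group has been found for any $d\ge2$.

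We answer this question here. Let us call a rank two vector bundle on $\PP^2$ an \emph{instanton} if its restriction to the line at infinity is trivial. We prove that
\begin{equation}\label{main}
\GL_2(k[x,y])/k^\times=\free_{E}\ \Gamma_E\,,
\end{equation}
a free product over all isomorphism classes of instantons (Theorem~\ref{thmpoly}). The trivial bundle contributes Nagao's amalgam. Every other instanton with a non-zero section contributes a group of matrices~\eqref{cohn} with fixed $a,b$, and an instanton without sections contributes a free group of rank $|k|$. A matrix of degree $N$ involves only the factors with $c_2(E)\le N^2/4$. For $d\ge3$ we obtain a decomposition with factors of the same three kinds, although without a distinguished basis of the free part. This is enough to show that the groups $\GL_2(k[x_1,\dots,x_d])$ with $d\ge2$ are all isomorphic.

The same question makes sense for matrices of differential operators, that is, for the first Weyl algebra $A$ over $\C$. Here again the analogue of Suslin's theorem holds for $r\ge3$, see~\cite{Ad}. By the work of Berest and Wilson~\cite{BW}, which builds on~\cite{CH,Wi}, the isomorphism classes of right ideals of $A$ are the points of the Calogero--Moser spaces. We show that $\GL_2(A)/\C^\times$ is the free product of explicit amalgams, one for each unordered pair of such points, and of a free group whose basis is labelled by noncommutative instantons (Theorem~\ref{thmweyl}).

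Our approach follows Serre's treatment of $\GL_2$ over an affine curve~\cite{Se}: the group acts on the Bruhat--Tits tree at infinity, and the orbits are vector bundles. For curves, the part of the quotient formed by decomposable bundles was analysed in detail by Wendt~\cite{We}, and our Section~\ref{sec3} is similar in spirit. In our situation the vertices of the quotient form families of unbounded dimension. The main new point is that this graph can nevertheless be described, because the discriminant $4c_2-c_1^2$ behaves on the tree like a Morse function whose only critical points are the instantons. The edges are elementary transformations in the sense of Maruyama~\cite{Ma}, and our treatment of infinite descending paths resembles an argument of Langton~\cite{La}. We work with Hilbert functions of filtered modules, which allows us to deal with both algebras at once.

The paper is organised as follows. Section~\ref{sec2} introduces the tree for a general class of filtered algebras, and Section~\ref{sec3} proves a free product decomposition for all of them. In Section~\ref{sec4} we restrict to two variables and find a basis of the free factor. The results for polynomial rings and for the Weyl algebra are derived in Sections~\ref{sec5} and~\ref{sec6}. The last section lists some questions that remain open.

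\section{Filtered algebras and the Bruhat--Tits tree}\label{sec2}

\subsection{Modules and lattices}
Let $A=\bigcup_{j\ge0}A_j$ be a filtered algebra over a field $k$, with $A_0=k\ne A$, such that $S=\gr A$ is a finitely generated commutative domain. We assume throughout that one of the following holds:
\begin{itemize}
\item[(a)] $A=k[x_1,\dots,x_d]$, filtered by the total degree;
\item[(b)] $k$ is algebraically closed.
\end{itemize}
Case (b) includes the Weyl algebras, the enveloping algebras of finite-dimensional Lie algebras, and the spherical rational Cherednik algebras.

The algebra $A$ is a left and right noetherian domain, so it has a skew field of fractions $D$. The degree extends to $D$, and $-\deg$ is a discrete valuation, which we rescale so that its value group is $\Z$. Put $D_j=\{u\in D\mid\deg u\le j\}$. Then $D_0$ is the valuation ring, and $\gr D$ is obtained from $S$ by inverting the non-zero homogeneous elements. In both cases (a) and (b), an element of $D$ that is algebraic over $k$ belongs to $k$.

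By a \emph{module} we mean a finitely generated torsion-free right $A$-module $P$, viewed inside the vector space $P\otimes_AD$. A \emph{lattice} in this space is a finitely generated $D_0$-submodule $L$ that spans it. We write
\[
L_j=LD_j\,,\qquad P_j(L)=P\cap L_j\,,\qquad \gr_LP=\bigoplus_jP_j(L)/P_{j-1}(L)\,.
\]
If $P$ has rank $r$, then by clearing left denominators we may assume that $P\subset A^r$, and then $P_j(L)\subset A_{j+c}^r$ for some $c$ independent of $j$. Therefore the spaces $P_j(L)$ are finite-dimensional and vanish for $j\ll0$. Since the Rees algebra of $A$ is noetherian, the $S$-module $\gr_LP$ is finitely generated. It is contained in the free $\gr D$-module $\bigoplus_jL_j/L_{j-1}$ and spans it, so it is torsion-free of rank $r$.

Modules of rank one can be realised inside $D$, and homomorphisms between them are then left multiplications by elements of $D$.

\begin{lemma}\label{rankone}
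Let $P,Q\subset D$ be modules of rank one. Then $\Hom(Q,P)$ is infinite-dimensional, and every non-scalar element of $\End P$ has positive degree. In particular, $\mathrm{Aut}\,P=k^\times$.
\end{lemma}

\noindent{\bf Proof.} For the first claim we may assume that $Q\subset A$, and then $P\subset\Hom(Q,P)$. An endomorphism of degree $\le0$ preserves the finite-dimensional spaces $P\cap D_j$, so it is algebraic over $k$ and hence scalar. \qed

\subsection{The tree}
Put $M=A^2$ and $G=\PGL_2(A):=\GL_2(A)/k^\times$. We recall the Bruhat--Tits tree $\T$ from~\cite[II.1.1]{Se}, where the field is not required to be commutative. Its vertices are the lattices in $D^2$ up to the shifts $L\mapsto L_j$; we use the same letter for a lattice and its vertex. The neighbours of $L$ are the lattices $L'$ with $L_{-1}\subsetneq L'\subsetneq L$, so they correspond to the lines in $L/L_{-1}$. The geodesic between two lattices $L$ and $K$ consists of the lattices $L\cap K_j$. A path $L=L^0\supset L^1\supset\dots\supset L^t$, with steps of colength one, has no backtracking if and only if $L/L^t$ is cyclic.

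From now on a \emph{line} means a one-dimensional subspace $\xi\subset D^2$. The \emph{ray from $L$ towards $\xi$} is the path
\[
L^t=(L\cap\xi)+L_{-t}\,,\qquad t\ge0\,.
\]
Any two rays towards the same line eventually coincide.

The group $G$ acts on $\T$. For a lattice $L$, put $R_L=\{f\in\Mat_2(A)\mid fL\subset L\}$. This algebra acts faithfully on $M_j(L)$ for large $j$, so it is finite-dimensional.

\begin{lemma}\label{stab}
The stabiliser of the vertex $L$ in $G$ is $R_L^\times/k^\times$, and no element of $G$ inverts an edge.
\end{lemma}

\noindent{\bf Proof.} If $gL=L_s$, then $g$ maps $M_j(L)$ onto $M_{j+s}(L)$ for all $j$. Looking at the first non-zero space we see that $s=0$. If $g$ inverted the edge $L\supset L'$, we would have $gL=L'_s$ and $gL'=L_{s-1}$ for some $s$. Then $g^2L=L_{2s-1}$, which is impossible. \qed

\medskip
Let us call $f\in\Mat_2(A)$ \emph{algebraic} if $\dim k[f]<\infty$. The lattices preserved by such $f$ form a subtree $\T^f$, by the above description of geodesics. It is non-empty because it contains $k[f]L$ for any $L$.

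\section{Free product decomposition}\label{sec3}

\subsection{Blocks}
With a line $\xi$ we associate two modules of rank one,
\[
P_\xi=M\cap\xi\,,\qquad Q_\xi=M/P_\xi\,.
\]
Two lines $\xi,\eta$ are \emph{complementary} if $M=P_\xi\oplus P_\eta$. The classes of the equivalence relation generated by this will be called \emph{blocks}. A line is \emph{split} if $P_\xi$ is a direct summand of $M$. A non-split line forms a block by itself. In a block of split lines, the unordered pair of isomorphism classes $\{P_\xi,Q_\xi\}$ does not depend on $\xi$, and we call it the \emph{type} of the block. Two decompositions of $M$ with isomorphic summands differ by an automorphism, so the blocks of a given type form one $G$-orbit. The blocks of type $\{A,A\}$ will be called \emph{principal}.

By a \emph{singular} matrix we mean an algebraic matrix of rank one over $D$. Such a matrix acts on its image by an algebraic element of $D$, that is, by a scalar. Hence either $f^2=0$ and $\ker f=\im f$, or $f$ is a multiple of an idempotent and $\ker f$, $\im f$ are complementary. In both cases these two lines lie in the same block, and we say that $f$ belongs to it. For a block $\Xi$, let $\T_\Xi$ be the union of the subtrees $\T^f$ over all singular $f$ that belong to $\Xi$.

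\begin{lemma}\label{blocks}
{\rm(1)} $\T_\Xi$ is a subtree, and it contains a tail of every ray towards a line of $\Xi$.

{\rm(2)} The subtrees $\T_\Xi$ are pairwise disjoint.

{\rm(3)} For every non-scalar algebraic $f$, the subtree $\T^f$ lies in some $\T_\Xi$.
\end{lemma}

\noindent{\bf Proof.} (1) Let $f$ be singular and let $\xi$ be its kernel or image. There is a basis $e_1\in\xi$, $e_2$ of $D^2$ in which $f$ is upper triangular with entries in $k$. Then $f$ preserves all the lattices $e_1D_0+e_2D_{-t}$, $t\ge0$, so $\T^f$ contains a ray towards $\xi$. Every line is the image of a nilpotent matrix, since $\Hom(Q_\xi,P_\xi)\ne0$, and two complementary lines are the kernel and the image of an idempotent. Both assertions follow.

(2) Let $f,g\in R_L$ be singular. If $fg=0$, then $\im g=\ker f$. Otherwise $fg\in R_L$ is singular, with image $\im f$ and kernel $\ker g$. In either case $f$ and $g$ belong to the same block.

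(3) If the minimal polynomial of $f$ has a root $\lambda\in k$, then $f-\lambda$ is singular and $\T^f=\T^{f-\lambda}$. Otherwise we are in case (a). The trace and the determinant of $f$ are algebraic, so they lie in $k$, and $k'=k[f]$ is a quadratic field. Now $M$ is a maximal Cohen--Macaulay module of rank one over the polynomial ring $k'\otimes A$, so it is projective and hence free. This means that $f$ is conjugate under $\GL_2(A)$ to a constant matrix, and we may assume that it is constant. Then $f$ preserves the standard lattice $D_0^2$. It preserves none of its neighbours, because it has no eigenvalue in the residue field, which is purely transcendental over $k$. Thus $\T^f$ is a single vertex, and this vertex is also preserved by a diagonal idempotent. \qed

\subsection{Stabilisers of blocks}
For a non-split line $\xi$, let $U_\xi$ be the group of automorphisms of $M$ acting trivially on $P_\xi$ and $Q_\xi$. It is isomorphic to the additive group of $\Hom(Q_\xi,P_\xi)$ and embeds into $G$.

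Given a decomposition $M=P\oplus Q$ into modules of rank one, let $B(P,Q)\subset G$ be the stabiliser of $P$. By Lemma~\ref{rankone},
\[
B(P,Q)=\left\{\begin{pmatrix}\alpha&b\\0&\beta\end{pmatrix}\ \Big|\ \alpha,\beta\in k^\times,\ b\in\Hom(Q,P)\right\}\Big/k^\times\,.
\]
Similarly, $B(Q,P)$ consists of the lower triangular matrices, and the intersection of the two groups is the torus $T\simeq k^\times$. Let $\Gamma(P,Q)$ be the subgroup that they generate. For example, $\Gamma(A,A)=\GE_2(A)/k^\times$. If $P\simeq Q$, we identify $P$ with $Q$. Then $\Gamma(P,P)$ contains $\PGL_2(k)$, whose upper triangular subgroup we denote by $B_0$.

\begin{prop}\label{groups}
The stabiliser $G_\Xi$ of a block is $U_\xi$ if $\Xi$ consists of a non-split line $\xi$, and is $\Gamma(P_\xi,P_\eta)$ if $\Xi$ contains complementary lines $\xi,\eta$. Moreover,
\begin{equation}\label{amalgam}
\Gamma(P,Q)=\begin{cases}B(P,Q)*_TB(Q,P)&\text{if }P\not\simeq Q\,,\\
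\PGL_2(k)*_{B_0}B(P,P)&\text{if }P=Q\,.\end{cases}
\end{equation}
\end{prop}

\noindent{\bf Proof.} An automorphism $g$ preserving $\xi$ acts on $P_\xi$ and $Q_\xi$ by scalars $\alpha$ and $\beta$. If $\alpha\ne\beta$, then $(g-\beta)/(\alpha-\beta)$ is a projection onto $P_\xi$. This proves the claim for non-split lines.

In the split case, the stabiliser of a line acts transitively on the lines complementary to it. Hence $\Gamma(P_\xi,P_\eta)$ acts transitively on the unordered complementary pairs in $\Xi$. An element of $G$ preserving $\{\xi,\eta\}$ either lies in $T$, or interchanges $P_\xi$ and $P_\eta$, in which case it lies in $\PGL_2(k)$. Therefore $G_\Xi=\Gamma(P_\xi,P_\eta)$.

Formula~\eqref{amalgam} follows by the usual ping-pong argument (for $P=Q$ it goes back to~\cite{N,C}). Realise $P,Q$ inside $D$. For $s\in\frac12+\Z$, let $\Omega_+$ and $\Omega_-$ be the sets of non-zero $(u,v)\in D^2$ with $\deg u-\deg v>s$ and $<s$, respectively. An upper triangular matrix whose corner entry $b$ has $\deg b>s$ maps $\Omega_-$ into $\Omega_+$. A lower triangular matrix whose corner entry $c$ has $\deg c>-s$ maps $\Omega_+$ into $\Omega_-$.

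If $P\not\simeq Q$, then $bc\in\End P$ is non-scalar for all non-zero $b\in\Hom(Q,P)$ and $c\in\Hom(P,Q)$. So $\deg b+\deg c>0$, and one value of $s$ serves for all such $b,c$. If $P=Q$, take $s=\frac12$. Then $B(P,P)\setminus B_0$ maps $\Omega_-$ into $\Omega_+$, and $\PGL_2(k)\setminus B_0$ maps $\Omega_+$ into $\Omega_-$. In both cases the amalgamated subgroup has infinite index in $B(P,Q)$, so the ping-pong lemma applies. \qed

\medskip
Let us now contract each of the subtrees $\T_\Xi$ to a vertex. By Lemmas~\ref{stab} and~\ref{blocks}, the result is a tree $\overline\T$ on which $G$ acts without inversions and with trivial edge stabilisers. The only non-trivial vertex stabilisers are the groups $G_\Xi$. Put $\Y=G\backslash\overline\T$, choose a maximal subtree of $\Y$ and lift it to $\overline\T$. The structure theorem for groups acting on trees~\cite[I.5.4]{Se} says that $G$ is the free product of the stabilisers of the lifted vertices and of a free group, which has one generator for each edge of $\Y$ outside the maximal subtree. This proves the following.

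\begin{theorem}\label{general}
With a suitable choice of representatives,
\[
\PGL_2(A)=\Big(\free_{\{P,Q\}}\Gamma(P,Q)\Big)*\Big(\free_{\xi}U_\xi\Big)*F\,.
\]
Here $\{P,Q\}$ runs over the unordered pairs of isomorphism classes of rank one modules with $P\oplus Q\simeq A^2$, $\xi$ runs over the $G$-orbits of non-split lines, and $F\simeq\pi_1(\Y)$ is a free group.
\end{theorem}

We always choose the lift so that it contains the block of the coordinate lines. Then $\GE_2(A)/k^\times$ itself is one of the factors.

\begin{remark}\label{quot}
Each $G_\Xi$ is generated by algebraic matrices, and each invertible algebraic matrix fixes a vertex. Hence $F$ is isomorphic to the quotient of $\GL_2(A)$ by the subgroup generated by its algebraic elements.
\end{remark}

\begin{cor}
Let $k$ have characteristic zero and let $i\ge1$. Then $H_i(G,\Z)$ is the direct sum of the following groups: a copy of $H_i(\PGL_2(k),\Z)$ for each factor $\Gamma(P,P)$, a copy of $H_i(k^\times,\Z)$ for each other factor $\Gamma(P,Q)$, the groups $\Lambda^i_\Q U_\xi$, and, if $i=1$, the abelianisation of $F$.
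\end{cor}

\noindent{\bf Proof.} The homology of a $\Q$-vector space $W$ in degree $q\ge1$ is $\Lambda^q_\Q W$. If $T=k^\times$ acts on $W$ by scalars, then $2\in T$ acts on this space as $2^q$, so $H_*(T,\Lambda_\Q^qW)=0$. Hence the inclusions of $T$ into $B_0$, $B(P,Q)$ and $B(Q,P)$ induce isomorphisms on homology. It remains to apply the Mayer--Vietoris sequence to~\eqref{amalgam}. \qed

\section{Reduction theory in two variables}\label{sec4}

In this section $A$ is either $k[x,y]$, or the Weyl algebra $\C\langle x,y\rangle/(yx-xy-1)$ with $k=\C$. In both cases $\deg x=\deg y=1$ and $S=k[x,y]$. Our aim is to find a maximal subtree of $\Y$.

\subsection{Charge and discriminant}
For a lattice $L\subset D^2$, the graded module $\gr_LM$ defines a rank two vector bundle $V_L$ on $\PP^1=\mathrm{Proj}\,S$, with generic fibre $L/L_{-1}$. By the Birkhoff--Grothendieck theorem, which holds over any field,
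\[
V_L\simeq\OO(p)\oplus\OO(q)\,,\qquad p\ge q\,.
\]
Being torsion-free, $\gr_LM$ embeds into $\bigoplus_jH^0(V_L(j))=S(p)\oplus S(q)$ with finite codimension. We call this codimension $n(L)\ge0$ the \emph{charge} of $L$, and put
\[
\Delta(L)=4n(L)-(p-q)^2\,.
\]
Both are $G$-invariant functions of the vertex. For large $j$ we have
\begin{equation}\label{hilb}
\begin{split}
\dim M_j(L)&=\binom{j+p+2}2+\binom{j+q+2}2-n(L)\\
&=\Big(j+\frac{p+q+3}2\Big)^2-\frac{1+\Delta(L)}4\,.
\end{split}
\end{equation}
A vertex with $p=q$ will be called an \emph{instanton}, and we then normalise $L$ so that $p=q=0$.

For a module $P$ of rank one, all lattices are shifts of one another. The graded module embeds with finite codimension $n(P)$ into some $S(r)$, so that
\begin{equation}\label{hilb1}
\dim P_j=\binom{j+r+2}2-n(P)\qquad(j\gg0)\,,
\end{equation}
and $n(P)$ depends only on the isomorphism class of $P$. The number $n(P_\xi)+n(Q_\xi)$ is the same for all lines $\xi$ in a block $\Xi$, and we denote it by $n(\Xi)$.

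The neighbours $L'$ of $L$ correspond to the lines in the generic fibre of $V_L$, that is, to the line subbundles $N\subset V_L$. We call the edge from $L$ to $L'$ \emph{descending} if $\Delta(L')<\Delta(L)$.

\begin{lemma}\label{step}
{\rm(1)} If $a=\deg N$ and $b=\deg V_L/N$, then
\begin{equation}\label{jump}
\Delta(L')=\Delta(L)+2(b-a)-1\,.
\end{equation}
The edge is descending if and only if $a=p$. Thus the descending edges at an instanton are parametrised by $\PP^1(k)$, and every other vertex has exactly one descending edge.

{\rm(2)} Along a descending edge $n(L')\le n(L)$, with equality only if $V_{L'}\simeq\OO(p)\oplus\OO(q-1)$.
\end{lemma}

\noindent{\bf Proof.} Consider the graded $S$-modules
\[
C'=\bigoplus_jM_j(L')/M_{j-1}(L)\,,\qquad C''=\bigoplus_jM_j(L)/M_j(L')\,.
\]
They are the kernel and the image of the map $\gr_LM\to\bigoplus_jL_j/L'_j$. So they are torsion-free, and their sheaves are $N$ and $V_L/N$. In particular,
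\begin{equation}\label{sub}
M_j(L)/M_j(L')\subset H^0(\OO(b+j))\,,
\end{equation}
with equality for large $j$. Subtracting $j+b+1$ from~\eqref{hilb} and completing the square gives~\eqref{jump}. The edge is descending when $a\ge b$, and this is equivalent to $a=p$, because a line subbundle of degree greater than $q$ has degree $p$.

For (2), the exact sequence $0\to C''(-1)\to\gr_{L'}M\to C'\to0$ gives
\[
0\to\OO(q-1)\to V_{L'}\to\OO(p)\to0\,.
\]
Hence the splitting type $(p',q')$ of $V_{L'}$ satisfies $p'\le p$ and $p'+q'=p+q-1$, so that $0\le p'-q'\le p-q+1$. On the other hand, \eqref{jump} reads
\[
4n(L')-(p'-q')^2=4n(L)-(p-q+1)^2\,,
\]
and the claim follows. \qed

\subsection{Descending rays}
Given a lattice $L$ and a line $\xi$, let $N_\xi\subset V_L$ be the subbundle corresponding to the first edge of the ray from $L$ towards $\xi$. We filter $P_\xi$ using the lattice $L\cap\xi$. Then $\gr P_\xi\subset\gr_LM$ defines a subsheaf of $N_\xi$. We say that $\xi$ is \emph{adapted} to $L$ if this subsheaf has the largest possible degree, $p$. In that case it coincides with $N_\xi$.

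\begin{lemma}\label{adapted}
{\rm(1)} If $\xi$ is adapted to $L$, then $n(L)=n(P_\xi)+n(Q_\xi)$.

{\rm(2)} Two distinct lines $\xi,\eta$ adapted to an instanton $L$ are complementary, and $L=(L\cap\xi)\oplus(L\cap\eta)$.

{\rm(3)} For an instanton $L$, the natural map $f\mapsto\bar f$ from $R_L$ to $\End V_L=\Mat_2(k)$ is injective. If $f\in R_L$ is singular, then $\xi=\im f$ is adapted to $L$ and $N_\xi=\im\bar f$.
\end{lemma}

\noindent{\bf Proof.} (1) Put $Q=Q_\xi$. Let $\bar L$ be the image of $L$ in $D^2/\xi$, and let $\bar M_j\subset Q_j(\bar L)$ be the image of $M_j(L)$. The graded module of the filtration $\{\bar M_j\}$ is $\gr_LM/\gr P_\xi$, and its sheaf $V_L/N_\xi\simeq\OO(q)$ has no torsion. The map from this module to $\gr_{\bar L}Q$ is generically bijective, so it is injective in all degrees greater than some $j_0$. Thus for $i>j_0$ no element of $\bar M_i\setminus\bar M_{i-1}$ lies in $Q_{i-1}(\bar L)$. This means that $\bar M_j=Q_j(\bar L)$ for $j\ge j_0$. Now compare~\eqref{hilb} with~\eqref{hilb1}.

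(2) By~\eqref{hilb} and~\eqref{hilb1}, the subspace $(P_\xi\cap L_j)\oplus(P_\eta\cap L_j)$ has bounded codimension in $M_j(L)$. If we had $N_\xi=N_\eta$, it would lie in $M_j(L')$ for a neighbour $L'$, whose codimension is unbounded. So $N_\xi\ne N_\eta$, and $L$ splits by Nakayama's lemma. It also follows that $M/(P_\xi\oplus P_\eta)$ is finite-dimensional. The Weyl algebra has no non-zero finite-dimensional representations. Over $k[x,y]$ the modules $P_\xi,P_\eta$ are reflexive of rank one, hence free, and the cokernel of a square matrix is either zero or supported on a curve. In both cases $M=P_\xi\oplus P_\eta$.

(3) Let $f\ne0$, and let $s\ge0$ be the largest integer with $fL\subset L_{-s}$. Then $f$ induces a non-zero map $V_L\to V_L(-s)$. As $V_L$ is trivial, $s=0$ and $\bar f\ne0$. If $f$ is singular with image $\xi$, then $\bar f$ maps $\gr_LM$ into $\gr P_\xi$. So $\bar f$ has rank one, and the sheaf of $\gr P_\xi$ contains the degree zero subbundle $\im\bar f$. \qed

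\begin{lemma}\label{ray}
If the charge is constant along an infinite descending path starting at $L$, then this path is the ray towards a line adapted to $L$.
\end{lemma}

\noindent{\bf Proof.} Write the path as $L=L^0\supset L^1\supset\cdots$, and put $n=n(L)$ and $K=\bigcap_tL^t$. By Lemma~\ref{step}(2), $V_{L^t}\simeq\OO(p)\oplus\OO(q-t)$. By~\eqref{sub}, we have $M_j(L^t)=M_j(L^{t+1})$ as soon as $t>j+q$. Therefore $M\cap KD_j=M_j(L^t)$ for such $t$, and the definition of the charge of $L^t$ gives
\begin{equation}\label{lower}
\dim(M\cap KD_j)\ge\binom{j+p+2}2-n\qquad(j\ge-p)\,.
\end{equation}
In particular, $K\ne0$. Since $\Delta$ decreases, the path has no backtracking, so $L/L^t$ is cyclic of length $t$, with socle $L^{t-1}/L^t$. If $u\in L$ and $uD_{-1}\subset K$, then $u\in L^{t-1}$ for all $t$. Hence $L/K$ is torsion-free. It follows that $K=L\cap\xi$ for a line $\xi$, and comparing colengths we get $L^t=K+L_{-t}$. Finally, \eqref{lower} and~\eqref{hilb1} show that the sheaf of $\gr P_\xi$ has degree at least $p$. \qed

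\medskip
The charge is a non-negative integer that does not increase along descending edges. So Lemma~\ref{ray} applies to a tail of any infinite descending path. Together with Lemmas~\ref{blocks}(1) and~\ref{adapted}(1), this gives the next statement.

\begin{cor}\label{end}
Every infinite descending path eventually stays in one of the subtrees $\T_\Xi$, and the limit of the charge along it is $n(\Xi)$.
\end{cor}

\subsection{A basis of the free factor}
By an \emph{exit} of a block $\Xi$ we mean a descending edge that starts in $\T_\Xi$ and does not lie in it. If $p>q$, then every endomorphism of $V_L$ preserves $\OO(p)$, so every $f\in R_L$ preserves the descending edge at $L$. Therefore exits start at instantons.

\begin{lemma}\label{drop}
{\rm(1)} If $L\in\T_\Xi$, then $n(\Xi)\le n(L)$, with equality when $L$ is an instanton.

{\rm(2)} If a descending path begins with an exit of $\Xi$ and ends in $\T_{\Xi'}$, then $n(\Xi')<n(\Xi)$.
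\end{lemma}

\noindent{\bf Proof.} Let $f\in R_L$ be singular. Some descending edge at $L$ lies in $\T^f$: at an instanton, take the one given by $\im\bar f$. Hence every vertex of $\T_\Xi$ is the origin of an infinite descending path inside $\T_\Xi$. Part (1) now follows from Corollary~\ref{end} and Lemma~\ref{adapted}(1),(3).

For (2), let $L$ be the instanton at which the path starts, and continue the path to infinity inside $\T_{\Xi'}$. The charge goes from $n(L)=n(\Xi)$ down to $n(\Xi')$. Suppose that these are equal. By Lemma~\ref{ray}, the path is then the ray towards a line $\eta$ adapted to $L$. Take a singular $f\in R_L$ and put $\xi=\im f$. This line is also adapted to $L$, and the edge given by $N_\xi=\im\bar f$ lies in $\T_\Xi$, so $\xi\ne\eta$. By Lemma~\ref{adapted}(2), the projection onto $\eta$ along $\xi$ belongs to $R_L$. It preserves the whole ray, so the first edge lies in $\T_\Xi$, a contradiction. \qed

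\medskip
An instanton is \emph{simple} if $R_L=k$. By Lemma~\ref{blocks}(3), this is the same as lying in none of the $\T_\Xi$. Let us orient all edges of $\Y$ in the descending direction and call them arrows. The arrows leaving a block $\Xi$ are the $G_\Xi$-orbits of its exits. The arrows leaving a simple instanton are parametrised by $\PP^1(k)$, and every other vertex has one outgoing arrow. The principal blocks have $n(\Xi)=0$, so by Lemma~\ref{drop} no arrow leaves the corresponding vertex $o$ of $\Y$.

\begin{prop}\label{basis}
Suppose that every non-principal block has an exit, and choose one outgoing arrow at each vertex of $\Y$ other than $o$. Then the chosen arrows form a maximal subtree. Consequently, $F$ is freely generated by the remaining arrows.
\end{prop}

\noindent{\bf Proof.} It is enough to show that, following the chosen arrows from any vertex, we arrive at $o$. As long as we do not meet a block, our route lifts to a descending path in $\T$. So by Corollary~\ref{end} we reach a block after finitely many steps. By Lemma~\ref{drop}(2), the numbers $n(\Xi)$ of the successive blocks on the route strictly decrease. Hence the route terminates, and it can do so only at $o$. \qed

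\section{Polynomial rings and instanton bundles}\label{sec5}

Let first $A=k[x_1,\dots,x_d]$. For any line $\xi$, the module $P_\xi$ is generated by a column $s$ with coprime entries $a,b$, and $Q_\xi$ is isomorphic to the ideal $I=(a,b)$. The line is split if and only if $I=A$, so all blocks of split lines are principal. Since $\Hom(I,A)=A$, for a non-split line the group $U_\xi\simeq(A,+)$ consists of the Cohn matrices~\eqref{cohn} with $h\in A$.

\subsection{Case of two variables}
Let $A=k[x,y]$, and let $\ell\subset\PP^2$ be the line at infinity. A lattice $L$ defines a sheaf $E_L$ on $\PP^2$, whose sections are regular on $\Af^2$ and belong to $L$ at the generic point of $\ell$. This sheaf is reflexive, hence locally free, and
\[
H^0(E_L(j))=M_j(L)\,,\qquad E_L|_\ell=V_L\,,\qquad\End E_L=R_L\,.
\]
By Seshadri's theorem~\cite{Ses}, every vector bundle on $\Af^2$ is trivial. Therefore the $G$-orbits of vertices of $\T$ are the isomorphism classes of rank two bundles on $\PP^2$, up to twist. The instantons of Section~\ref{sec4} become those of the Introduction. By Riemann--Roch and~\eqref{hilb}, we have $\Delta=4c_2-c_1^2$, and the charge of an instanton is $c_2$.

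Since an instanton $E$ has $H^0(E(-1))=0$, the space $H^0(E)$ embeds into $H^0(E|_\ell)=k^2$. If $h^0(E)=2$, the wedge product of two independent sections is a non-zero constant, so $E$ is trivial.

\begin{lemma}\label{serre}
An instanton $E$ is simple if and only if $h^0(E)=0$. The principal blocks contain only the trivial instanton. A non-principal block contains exactly one isomorphism class of instantons, and has exactly one orbit of exits.
\end{lemma}

\noindent{\bf Proof.} Let $\xi$, $s$, $I$ be as above, and let $Z\subset\Af^2$ be the finite scheme defined by $I$. The line $\xi$ is adapted to an instanton $L$ exactly when $s$ extends to a section of $E_L$. Such a section has no zeros on $\ell$, so in this case the sequence $0\to A\to M\to I\to0$ extends to an exact sequence
\begin{equation}\label{ext}
0\to\OO\to E_L\to\mathcal I_Z\to0\,.
\end{equation}
Conversely, the middle term of any such extension of the affine sequence is locally free and trivial on $\ell$. It has the nilpotent endomorphism $\epsilon\colon E_L\to\mathcal I_Z\subset\OO\to E_L$, so $L$ lies in the subtree of the block of $\xi$.

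Any non-zero section of an instanton has no zeros on $\ell$, so its zero scheme is finite and its components are coprime. Thus it arises as above. Together with Lemma~\ref{adapted}(3), this proves the first claim, and shows that the instantons in $\T_\Xi$ are the extensions~\eqref{ext} with $\xi\in\Xi$. For a principal block $Z=\emptyset$, so $E_L$ is trivial.

Let $\xi$ be non-split. Since $H^1(\PP^2,\OO)=H^2(\PP^2,\OO)=0$, the local-to-global sequence shows that the restriction map $\Ext^1_{\PP^2}(\mathcal I_Z,\OO)\to\Ext^1_A(I,A)$ is bijective. So the extension~\eqref{ext} exists, and it is unique up to the action of $U_\xi$. All singular elements of $R_L$ are nilpotent with image $\xi$, so they are multiples of $\epsilon$ by Lemma~\ref{adapted}(3). Hence $N_\xi$ gives the only descending edge at $L$ that lies in $\T_\Xi$. The group $1+k\epsilon$ permutes the other points of $\PP^1(k)$ transitively. \qed

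\medskip
We can now apply Proposition~\ref{basis}. All arrows leaving the blocks are chosen, and the remaining arrows start at simple instantons. Theorem~\ref{general} takes the following form.

\begin{theorem}\label{thmpoly}
For any field $k$, the group $\PGL_2(k[x,y])$ is the free product of subgroups $\Gamma_E$, one for each isomorphism class of rank two vector bundles $E$ on $\PP^2_k$ that are trivial on $\ell$. These subgroups are as follows.
\begin{enumerate}
\item If $E$ is trivial, then $\Gamma_E=\GE_2(k[x,y])/k^\times=\PGL_2(k)*_{B_0}B(A,A)$.
\item If $h^0(E)=1$, then $\Gamma_E\simeq(k[x,y],+)$ is the group of matrices~\eqref{cohn}, where $a,b$ are the components of the section in a suitable trivialisation of $E|_{\Af^2}$.
\item If $h^0(E)=0$, then $\Gamma_E$ is free of rank $|k|$. It has one generator for each degree zero line subbundle $N\subset E|_\ell$, with one arbitrarily chosen subbundle omitted.
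\end{enumerate}
\end{theorem}

In terms of bundles, lifting the maximal subtree fixes a trivialisation over $\Af^2$ of each bundle outside the blocks, compatible with the chosen elementary transformations. The generator attached to $(E,N)$ is the transition matrix between the trivialisations of $E$ and of $E'=\ker(E\to E|_\ell/N)$. If $E'$ lies in a block, one takes any trivialisation that puts it into the lifted block.

\begin{cor}\label{degree}
A matrix in $\GL_2(k[x,y])$ whose entries have degree at most $N$ lies, modulo scalars, in the free product of the $\Gamma_E$ with $c_2(E)\le N^2/4$.
\end{cor}

\noindent{\bf Proof.} Let $g$ be the matrix. Its inverse also has degree at most $N$, so the geodesic $L^0,\dots,L^r$ from $D_0^2$ to $gD_0^2$ has length $r\le2N$. The degrees of two distinct line subbundles of $V_L$ have sum at most $\deg V_L$. Therefore~\eqref{jump} gives
\[
\Delta(L^{t-1})-2\Delta(L^t)+\Delta(L^{t+1})\ge-2\,.
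\]
Since $\Delta$ vanishes at both ends, $\Delta(L^t)\le t(r-t)\le N^2$. Every vertex of the geodesic is reached by descending along it, either from an endpoint or from a vertex with two descending edges. The latter is an instanton, so its charge is $\Delta/4$. Thus the charge is at most $N^2/4$ on the whole geodesic, and by Lemma~\ref{drop}(1) the same bound holds for all blocks that it meets. It remains to note that $g$ is a product of elements attached to the vertices and arrows of the image of the geodesic in $\Y$. \qed

\begin{example}
For an instanton, $h^0(E)\ge\chi(E)=2-c_2$. So the instantons of charge one have a section, and they correspond to the points $(\lambda,\mu)\in k^2$. Their groups are conjugate to the groups~\eqref{cohn} with $a=x-\lambda$, $b=y-\mu$. Cohn's original matrix corresponds to the origin.
\end{example}

\begin{example}\label{monad}
Simple instantons are provided by the ADHM construction, cf.~\cite{D}. Let $z=0$ be the equation of $\ell$, and let $X=E_{12}$, $Y=E_{21}$ be the $2\times2$ matrix units, so that $[X,Y]$ is invertible. For $m\ge1$, put $\widehat X=z^mX-x^m$, $\widehat Y=z^mY-y^m$ and consider the complex
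\[
\OO(-m)^2\xrightarrow{\ \alpha\ }\OO^6\xrightarrow{\ \beta\ }\OO(m)^2\,,\qquad
\alpha=\begin{pmatrix}\widehat X\\ \widehat Y\\-z^m[X,Y]\end{pmatrix},\quad
\beta=\begin{pmatrix}-\widehat Y&\widehat X&z^m\end{pmatrix}.
\]
At every point $\alpha$ is injective and $\beta$ is surjective. On $\ell$ the complex is the sum of $\OO^2$ and two exact Koszul complexes. So its cohomology $E$ is an instanton, with $c_2=2m^2$. Looking at the coefficients of $y^m$, $x^m$ and $z^m$ in turn, we see that $\beta$ is injective on global sections, so $h^0(E)=0$.

Thus over every field there are simple instantons of arbitrarily large charge. By Corollary~\ref{degree} and Remark~\ref{quot}, the algebraic matrices and the matrices of degree at most $N$ together do not generate $\GL_2(k[x,y])$, for any $N$.
\end{example}

\subsection{Any number of variables}
Put $\kappa=\max(|k|,\aleph_0)$, and let $H$ be the free product of $\kappa$ copies of $(k[t],+)$ and $\kappa$ copies of $\Z$.

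\begin{theorem}
For every field $k$ and every $d\ge2$,
\[
\GL_2(k[x_1,\dots,x_d])\simeq\GL_2(k[t])*_{k^\times}(k^\times\times H)\,.
\]
In particular, the isomorphism type of this group does not depend on $d\ge2$.
\end{theorem}

\noindent{\bf Proof.} We count the factors in Theorem~\ref{general}. The group has cardinality $\kappa$, so only lower bounds are needed. The ideal $I$ is an invariant of the orbit of $\xi$, and the ideals $(x_1-\lambda,x_2^m)$ give $\kappa$ orbits of non-split lines. For $d=2$ the rank of $F$ is $\kappa$, by Theorem~\ref{thmpoly} and Example~\ref{monad}. Setting $x_3=\dots=x_d=0$ defines a surjection onto $\GL_2(k[x_1,x_2])$ that takes algebraic matrices to algebraic ones. By Remark~\ref{quot}, the rank of $F$ is therefore $\kappa$ for all $d\ge2$.

Hence $G\simeq\Gamma(A,A)*H$. The extension $\GL_2(A)\to G$ is central, and it splits over each $U_\xi$ and over $F$. So $\GL_2(A)\simeq\GE_2(A)*_{k^\times}(k^\times\times H)$. Finally, a linear isomorphism $A\to k[t]$ sending $1$ to $1$ identifies the groups of upper triangular matrices. By~\eqref{amalgam} and Nagao's theorem, it induces an isomorphism $\GE_2(A)\simeq\GL_2(k[t])$. \qed

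\section{Weyl algebra and Calogero--Moser spaces}\label{sec6}

Now let $A$ be the Weyl algebra over $\C$. We use two known results. First, $A$ is a simple hereditary ring, and its finitely generated projective modules of rank at least two are free~\cite{Web}, \cite[Theorem~3.6]{St}. Therefore every line is split, and $P\oplus Q\simeq A^2$ for all modules $P,Q$ of rank one. Second, by~\cite{BW} the isomorphism classes of rank one modules are in bijection with the points of $\CM=\bigsqcup_{n\ge0}\CM_n$, where
\[
\CM_n=\{(X,Y)\in\Mat_n(\C)^2\mid\mathrm{rank}([X,Y]+1)\le1\}/\GL_n(\C)
\]
is the $n$-th Calogero--Moser space. So the $G$-orbits of blocks are the unordered pairs of points of $\CM$. It remains to find their exits.

\begin{lemma}\label{weyl1}
A block of type $\{P,Q\}$ contains exactly one orbit of decomposable instantons, that is, of instantons for which $R_L$ contains a non-trivial idempotent. These give one orbit of exits if $P\not\simeq Q$, and no exits if $P\simeq Q$. Any other non-simple instanton lies in a block of type $\{P,P\}$, and each orbit of such instantons gives one orbit of exits.
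\end{lemma}

\noindent{\bf Proof.} Call a lattice for a rank one module \emph{normalised} if $r=0$ in~\eqref{hilb1}. It is unique, so it is respected by isomorphisms. Conversely, a non-zero map $Q\to P$ that respects the normalised lattices has a finite-dimensional cokernel by~\eqref{hilb1}, so it is an isomorphism.

A decomposable instanton is the same as the sum of the normalised lattices for a decomposition $M=P\oplus Q$. This proves the first claim. By the above, its algebra $R_L\subset\Mat_2(\C)$ is the diagonal subalgebra if $P\not\simeq Q$, and is $\Mat_2(\C)$ otherwise. In the first case the exits are the points of $\PP^1(\C)\setminus\{0,\infty\}$, which form one $T$-orbit. In the second case there are none.

Any other subalgebra $R_L\ne\C$ of $\Mat_2(\C)$ has the form $\C[\epsilon]$ with $\epsilon^2=0$. The line $\xi=\im\epsilon$ is adapted to $L$, so $L$ induces the normalised lattices for $P_\xi$ and $Q_\xi$ (see the proof of Lemma~\ref{adapted}(1)). Hence $\epsilon$ induces an isomorphism $Q_\xi\to P_\xi$. The exits at $L$ are the points of $\PP^1(\C)\setminus\{N_\xi\}$, and $1+\C\epsilon$ permutes them transitively. \qed

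\medskip
Let $\mathcal J(P)$ be the set of orbits of indecomposable instantons in a block of type $\{P,P\}$. These are the non-split extensions of the filtered module $P$ by itself.

\begin{lemma}\label{weyl2}
The set $\mathcal J(P)$ is non-empty for every $P\not\simeq A$. Also, simple instantons exist.
\end{lemma}

\noindent{\bf Proof.} Multiplying on the left by suitable elements of $D$, we can realise any two modules $P,Q$ of rank one inside $D$ in such a way that $\gr P$ and $\gr Q$, taken with respect to $D_0$, are ideals of finite codimension in $S\subset\gr D$. Identify $M$ with $P\oplus Q$, and for $u\in\{x,y\}$ put
\[
L(u)=\{(a,b)\in D^2\mid a-ub\in D_0\,,\ b\in D_0\}\,.
\]
Let $j$ be large and $b\in Q\cap D_j$. The class of $ub$ lies in $S_{j+1}=\gr_{j+1}P$, so there is $a\in P$ with $a-ub\in D_j$. Thus $M_j(L(u))$ maps onto $Q\cap D_j$, with kernel $P\cap D_j$. It follows that $V_{L(u)}$ is an extension of $\OO$ by $\OO$. So $L(u)$ is an instanton, and $\xi=D\oplus0$ is adapted to it.

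Suppose that $u\notin\Hom(Q,P)+D_0$. By Lemma~\ref{adapted}(2), a second adapted line would be the graph of some $\varphi\in\Hom(Q,P)$ with $(\varphi,1)\in L(u)$, which is excluded. So $\xi$ is the only adapted line, and $L(u)$ is indecomposable. If $P=Q$, then $L(u)$ is preserved by $(a,b)\mapsto(b,0)$ and represents an element of $\mathcal J(P)$. If $P\not\simeq Q$, then $L(u)$ is simple, by the last paragraph of the previous proof.

To prove the first claim, it therefore suffices to show that $P\simeq A$ whenever $\End P$ contains elements $\tilde x\in x+D_0$ and $\tilde y\in y+D_0$. As $\gr D$ is commutative, the operators $v\mapsto\tilde xv-vx$ and $v\mapsto\tilde yv-vy$ preserve the finite-dimensional space $P\cap D_j$, which we take to be non-zero. Up to sign, their commutator is the left multiplication by $[\tilde y,\tilde x]-1$. This element is algebraic, hence scalar, and taking the trace we see that it is zero. So the two operators have a common eigenvector $v$:
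\[
\tilde xv=v(x+\alpha)\,,\qquad\tilde yv=v(y+\beta)\,,\qquad\alpha,\beta\in\C\,.
\]
Then $P'=v^{-1}P$ contains $A$ and is stable under left multiplication by $A$. The set $\{a\in A\mid aP'\subset A\}$ is a non-zero two-sided ideal, so it contains $1$, and $P'=A$.

For the second claim take $Q=A$ and any $P$ with $n(P)\ge2$. Then $\gr P$ does not contain both $x$ and $y$, so one of them lies outside $P+D_0=\Hom(A,P)+D_0$. An example is the annihilator $P$ of the class of $y^2$ in $A/xA$. Indeed, for $j\ge2$ the space $P\cap A_j$ has codimension $j+3$ in $A_j$, so its dimension is $\binom{j+1}2-2$, and $n(P)=2$. \qed

\medskip
By these two lemmas, every non-principal block has an exit. Combining Theorem~\ref{general} with Proposition~\ref{basis}, we obtain our last result.

\begin{theorem}\label{thmweyl}
For the first Weyl algebra $A$ over $\C$,
\[
\GL_2(A)/\C^\times=\Big(\free_{\{P,Q\}}\Gamma(P,Q)\Big)*F\,,
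\]
where $\{P,Q\}$ runs over all unordered pairs of points of $\CM$, not necessarily distinct, and $\Gamma(P,Q)$ is the amalgam~\eqref{amalgam}. The group $F$ is free of rank $2^{\aleph_0}$. It has a basis consisting of a copy of $\PP^1(\C)$ with one point removed for each orbit of simple instantons, and a copy of $\mathcal J(P)$ with one point removed for each $P\in\CM\setminus\CM_0$.
\end{theorem}

\begin{remark}
The groups $\Gamma(P,P)$ are perfect, while for $P\not\simeq Q$ the abelianisation of $\Gamma(P,Q)$ is $T$. So every pair of distinct points of $\CM$ defines a character $\GL_2(A)\to\C^\times$, and the abelianisation of $G$ is the direct sum of these copies of $\C^\times$ and of a free abelian group.
\end{remark}

\begin{remark}
Our instantons can be viewed as bundles on the noncommutative projective plane. Framed bundles of this kind are described in~\cite{KKO} by the deformed ADHM equation $[X,Y]+vw=1$, where in our case $v$ and $w$ have sizes $n\times2$ and $2\times n$. The solutions, up to conjugation, form the phase space of the spin Calogero--Moser system of Gibbons and Hermsen~\cite{GH}. We did not need this description for the proofs.
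\end{remark}

\section{Further questions}

We finish with three problems that the above results do not settle.

\subsection{} For three or more variables we have found the rank of $F$, but not a basis. Lemma~\ref{step} relies on the splitting of bundles on a line, and we do not know what should replace it when the divisor at infinity is a projective space of higher dimension.

\subsection{} The generators in Theorem~\ref{thmpoly}(3) are obtained by a finite sequence of elementary transformations. It would be useful to have closed formulas for them in terms of the ADHM data, and to describe the action of the automorphism group of the plane on $F$.

\subsection{} Theorem~\ref{general} applies to the noncommutative deformations of Kleinian singularities, whose projective modules are related to quiver varieties~\cite{BGK}. We expect that Section~\ref{sec4} has an analogue in that setting, with $\PP^1$ replaced by a weighted projective line.

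\end{document}
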